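\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\p}{\partial}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ti}{\tilde}
\newcommand{\no}[1]{{:}#1{:}}

\begin{document}

\title{A loop group formula for Witten's $r$-spin class}
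\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Witten's $r$-spin class is represented, in every genus, by
a sum of Hermitian squares of holomorphic forms made from the level
$r-2$ conformal blocks of $\SU(2)$. In particular, the class is
non-negative on every subvariety of the moduli space of stable curves.
\end{abstract}

\maketitle

\section{Introduction}

The fixed point formula of Alekseev, Meinrenken and Woodward \cite{AMW}
computes the quantization of a level $k$ loop group space by passing to
the maximal torus. Three operations are involved: multiplication by the
Weyl denominator, a shift of the level by the dual Coxeter number $c$,
and Fourier transform on a finite subgroup $T_{k+c}$ of the torus. For
flat connections on a surface the outcome is the Verlinde formula, which
counts conformal blocks. In physics, that formula is obtained by formally
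localizing the path integral of a gauged Wess--Zumino--Witten model
\cite{BT}.

In 1992 Witten \cite{Wi1} applied a formal fixed point argument to a
finer problem, in which the complex structure of the surface varies. He
considered the twisted $\SU(2)/\mathrm{U}(1)$ model at level $k$, also
known as the twisted $N=2$ minimal model. Its correlators are
differential forms on the moduli space $\M_{g,n}$ of curves. The fixed
points turned out to be $r$-th roots of a twisted canonical bundle, where
$r=k+2$, and their contribution is now called Witten's $r$-spin class
\cite{Wi2}. This class has since been constructed \cite{PV,Ch,FJR} and
computed \cite{PPZ1}, and its intersection numbers are known to solve the
Gelfand--Dickey hierarchy \cite{FSZ}. All of these works start from the
fixed point side. To our knowledge the equality with the conformal field
theory, from which the class arose, has remained unproved.

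We prove this equality for all $r$ and in all genera (Theorem
\ref{main}). The method is to apply the three operations to the conformal
blocks themselves. The Weyl denominator becomes a pair of free fermions,
the level becomes $r$, and the Fourier transform becomes an expansion in
theta functions indexed by $(T_r)^g\cong(\Z/2r)^g$. Each Fourier
coefficient gives a closed holomorphic form $\Omega$ on Teichm\"uller
space, and Witten's class of degree $2D$ on $\Mb_{g,n}$ is a positive
multiple of
$$\Big[\ \ii^{D^2}\sum\Omega\wedge\overline{\Omega}\ \Big].$$
No path integrals are used. The main step is to show that the forms
extend across the boundary of the moduli space and factorize there. This
is forced by the positivity of the square of a Dirac-type operator on the
loop group representations. The class is then identified by a theorem of
Pandharipande, Pixton and Zvonkine.

The formula has a consequence which is not visible on the fixed point
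side. In genus zero Witten's class is the top Chern class of a vector
bundle, but in higher genus it is a virtual class, and the known formulas
for it involve cancellations. We find that it nevertheless has
non-negative degree on \emph{every} subvariety of $\Mb_{g,n}$. In
particular all $r$-spin intersection numbers, with arbitrary $\psi$,
$\kappa$ and $\lambda$ insertions, are non-negative (Corollary
\ref{positive}).

Several ingredients come from earlier work. The coset model is due to Di
Vecchia, Petersen, Yu and Zheng \cite{DPYZ} and to Kazama and Suzuki
\cite{KS}; its chiral vectors were determined in \cite{LVW,HT}. Its
coupling to gravity was proposed in \cite{Li,DVV}. The recipe for closed
forms, and the expectation that only chiral states survive at a node, are
standard in topological string theory \cite{DVV,BCOV}; see \cite{KSV} for
an axiomatic account of such forms. Blau, Hussain and Thompson \cite{BHT}
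abelianized the model by path integral methods. Current correlators as
functions on the Jacobian, in the spirit of Feigin and Stoyanovsky, appear
in \cite{Ga,EF}. In genus zero our forms include those of Schechtman and
Varchenko, whose square integrability was proved by Ramadas \cite{Ra} and,
for other groups, by Belkale \cite{Be}. Finally, the $\SU(2)$ fusion rules
were found in a shift of Witten's class in \cite{PPZ2}.

Section \ref{sec:witten} recalls the characterization of Witten's class
and describes the differential forms that we use. Section
\ref{sec:review} reviews the coset model and its conformal blocks. The
formula is stated, and its terms are defined, in Section
\ref{sec:formula}. Section \ref{sec:proof} contains the proof. Some
computations with the prime form are collected in the Appendix.

\vskip.3in
\begin{center}{\bf Notation}\end{center}
\vskip.1in

We fix an integer $r\ge2$ and put $k=r-2$. The main theorem concerns
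$r\ge3$; the case $r=2$ serves to fix a normalization. For $m\in\Z$ let
$$m^*=-2-m,\qquad \Delta_m=\Delta_{m^*}=\frac{m(m+2)}{4r}.$$
We call $m$ \emph{regular} if $m\not\equiv-1 \bmod r$. This means that
$m+1$ labels a regular element of $T_r\cong\Z/2r$. A regular integer is
always written $m=a+rs$ with $0\le a\le k$. For a compact Riemann surface
$C$ of genus $g$ with a symplectic homology basis $\fa_i,\fb_i$ we use
the following objects (see \cite{Fa1}):
\begin{tabbing}
\indent \= $E(x,y)$, $B(x,y)$\quad \= \kill
\> $\omega=(\omega_i)$, $\tau$ \> normalized holomorphic differentials, period matrix\\
\> $A(y)$ \> Abel map $\int_{y_0}^y\omega$\\
\> $E(x,y)$, $B(x,y)$ \> prime form, Bergman kernel $\p_x\p_y\log E$\\
\> $S(x)$ \> defined by $E(x+z,x)=z(1-S(x)z^2/12+\cdots)$.
\end{tabbing}

\section{Witten's class and tame forms}\label{sec:witten}

\subsection{The $r$-spin class}
For $2g-2+n>0$ and $a\in\{0,\dots,k\}^n$ put
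$$D=\frac{k(g-1)+a_1+\dots+a_n}{r}.$$
Witten's class $W_{g,n}(a)$ lies in $H^{2D}(\Mb_{g,n})$, and is zero if
$D\notin\Z$. We need only the following characterization, which rests on
Teleman's classification of semisimple field theories \cite{Te}.

\begin{theorem}[Pandharipande--Pixton--Zvonkine \cite{PPZ1}]\label{ppz}
Let $r\ge3$. The $W_{g,n}(a)$ are the only classes in
$H^{2D}(\Mb_{g,n},\C)$, zero for $D\notin\Z$, with the following
properties.
\begin{enumerate}
\item[(W1)] They are equivariant under permutations of the marked points.
\item[(W2)] The pull-back of $W_{g,n}(a)$ under a gluing map is
$$\sum_{b=0}^kW_{g-1,n+2}(a,b,k-b)\quad\mbox{or}\quad
\sum_{b=0}^kW_{g',n'+1}(a',b)\otimes W_{g'',n''+1}(a'',k-b),$$
according as the node is non-separating or separating.
\item[(W3)] $W_{g,n+1}(a,0)$ is the pull-back of $W_{g,n}(a)$ under the
forgetful map.
\item[(W4)] $W_{0,3}(a)=1$ if $a_1+a_2+a_3=k$, and
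$\int W_{0,4}(1,1,k,k)=1/r$.
\end{enumerate}
\end{theorem}

\subsection{Tame forms}
Let $Y$ be a compact complex orbifold with a normal crossing divisor,
given locally by $q_1\cdots q_l=0$. Call a smooth form on the complement
\emph{tame} if, for some $N$, its pull-backs to the local branched covers
$q_i=t_i^N$ extend smoothly. Averaging the Poincar\'e lemma over the
covering group shows that tame forms are a fine resolution of the
constant sheaf on $Y$. Hence a closed tame form has a class in
$H^*(Y,\C)$.

Suppose $f$ is a holomorphic map to $Y$ from another such orbifold, and
each $f^*q_i$ is either zero or a unit times a monomial in boundary
coordinates. Then $f$ lifts locally to branched covers. This defines a
pull-back of tame forms, which induces the usual map in cohomology. The
gluing and forgetful maps of $\Mb_{g,n}$ are of this type.

A closed tame form is a \emph{sum of squares} if on the local covers it
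is a finite sum $\ii^{D^2}\sum\Omega\wedge\overline\Omega$ with
holomorphic $D$-forms $\Omega$. Products and pull-backs of sums of
squares are again sums of squares.

\begin{lemma}\label{squares}
Suppose $W\in H^{2D}(\Mb_{g,n})$ is represented by a sum of squares. Let
$f:Y\to\Mb_{g,n}$ be a morphism from a smooth projective variety of
dimension $D+l$, and let $H_1,\dots,H_l$ be nef divisor classes on $Y$.
Then $\int_Yf^*W\cdot H_1\cdots H_l\ge0$. If the $H_i$ are ample and the
integral vanishes, then $f^*W=0$.
\end{lemma}

\begin{proof}
By continuity we may assume that the $H_i$ are represented by K\"ahler
forms. Blow up $Y$ until the pull-back of tame forms is defined. The
product of $\ii^{D^2}\Omega\wedge\overline\Omega$ with the $l$ K\"ahler
forms is non-negative, and off the exceptional set it is positive
wherever $\Omega\ne0$. If the integral vanishes, then so does the
pulled-back form, and the cohomology of $Y$ injects into that of the
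blow-up.
\end{proof}

\section{Review of loop group representations and conformal blocks}
\label{sec:review}

\subsection{The coset model}
Let $H_\lambda$, $0\le\lambda\le k$, be the integrable highest weight
modules at level $k$ for the loop group of $\SU(2)$. The currents
$e(z)=\sum e_nz^{-n-1}$, $h(z)$, $f(z)$ are normalized by
$e(z)f(w)\sim k(z-w)^{-2}+h(w)(z-w)^{-1}$. Let $F$ be the Fock space of
the odd fields
$$b(z)=\sum b_nz^{-n-1},\quad c(z)=\sum c_nz^{-n},\qquad
b(z)c(w)\sim(z-w)^{-1}.$$
It is graded by the \emph{fermion number} $s$, the number of $b$'s minus
the number of $c$'s. The vectors of lowest energy in degree $s$ are the
multiples of a monomial $|s\ra$. This monomial is killed exactly by the
$b_n$ with $n\ge-s$ and the $c_n$ with $n>s$.

The spaces $M_\lambda=H_\lambda\otimes F$ are modules over the vertex
superalgebra $M_0$. We use the same letter for a vector of $M_0$ and its
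field. Let $T$ be the sum of the Sugawara vector and $\no{\p c\,b}$. Its
central charge is $3k/r-2=1-6/r$, and its modes are denoted $L_n$. Put
$$j=h+2\,\no{bc},\qquad T^{ab}=\frac{1}{4r}\no{jj}-\frac1{2r}\p j,$$
$$\sT=T-T^{ab},\qquad \sQ=ce,\qquad \sG=\frac1r\,bf.$$
Then $j(z)j(w)\sim2r(z-w)^{-2}$; this is the level shift. The eigenvalue
of $j_0$ is called the \emph{charge}, and a vector killed by all $j_n$
with $n>0$ is called \emph{$j$-primary}. The odd fields $\sQ$ and $\sG$
commute with $j$ and are Virasoro primary of weights $1$ and $2$. The
product $\sG(z)\sG(w)$ is regular, and
\begin{equation}\label{susy}
\sQ_0\sG=\sT .
\end{equation}
Indeed, $r$ times either side equals
$\no{ef}+h\,\no{cb}+k\,\no{\p c\,b}$. It follows that $\sT$ is primary of
weight $2$, commutes with $j$, and has modes
$\sL_n=\sQ_0\sG_n+\sG_n\sQ_0$.

\begin{lemma}[cf.\ \cite{LVW,HT}]\label{chiral}
On the vectors of charge $m$ in $\bigoplus_\lambda M_\lambda$ one has
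$L_0\ge\Delta_m$. If $m$ is not regular, the eigenvalue $\Delta_m$ does
not occur. If $m=a+rs$ is regular, its eigenspace is spanned by a single
vector $\phi_m=v_m\otimes|s\ra$. Here $v_m\in H_a$ for $s$ even,
$v_m\in H_{k-a}$ for $s$ odd, and
\begin{equation}\label{extremal}
e_nv_m=0\quad(n\ge-s),\qquad f_nv_m=0\quad(n>s).
\end{equation}
The vector $\phi_m$ is killed by $j_n,L_n$ for $n>0$ and by
$\sQ_n,\sG_n,\sL_n$ for $n\ge0$. If $a=0$ it is also killed by
$\sG_{-1}$.
\end{lemma}

\begin{proof}
The module $M_\lambda$ has an inner product with $e_n^\dagger=f_{-n}$ and
$b_n^\dagger=c_{-n}$. Then $\sQ_0^\dagger=r\sG_0$, and in charge $m$
$$L_0-\Delta_m=\frac1{2r}\sum_{n>0}j_n^\dagger j_n
+\frac1r\big(\sQ_0\sQ_0^\dagger+\sQ_0^\dagger\sQ_0\big)\ge0.$$
The kernel is spanned by tensor products of homogeneous vectors. The
second factor of such a product is a multiple of some $|s\ra$, since
otherwise we could lower its energy without changing the charge. Now
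$$\sQ_0(v\otimes|s\ra)=\sum_{n\ge-s}e_nv\otimes c_{-n}|s\ra,\qquad
r\sG_0(v\otimes|s\ra)=\sum_{n>s}f_nv\otimes b_{-n}|s\ra .$$
Both vanish exactly if $v$ satisfies \eqref{extremal}, and in that case
$h_nv=0$ for $n>0$. Condition \eqref{extremal} describes the highest
weight vectors for an affine Weyl group translate of the standard Borel
subalgebra. Each $H_\lambda$ contains one line of them, of $h_0$-weight
$\lambda+ks$ for $s$ even and $k-\lambda+ks$ for $s$ odd. This gives the
description of the kernel.

The positive modes kill $\phi_m$ because they preserve the charge and
lower $L_0$. If $a=0$, then $v_m$ is a highest weight vector of weight
zero for the $\mathfrak{sl}_2$ generated by $e_{-s},f_s$. Hence
$f_sv_m=0$, which gives $\sG_{-1}\phi_m=0$.
\end{proof}

Two of these vectors play a special role. Up to scalars they are
$$X=\phi_{2r}=e_{-1}^k\,b_{-2}b_{-1}|0\ra,\qquad
X'=\phi_{-2r}=f_{-1}^k\,c_{-1}c_0|0\ra .$$
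They are even vectors of $M_0$, killed by $\sL_{-1}$. Thus
$L_{-1}X=j_{-1}X$, that is, $\p X(z)=\no{j(z)X(z)}$. Solving this
equation, we find that if $u$ is $j$-primary of charge $m$, then
\begin{equation}\label{vertex}
X(z)u=z^m\exp\Big(\sum_{n>0}\frac{z^n}{n}j_{-n}\Big)u'
\end{equation}
for some vector $u'$. The same holds for $X'$, with $-m$ and $-j$. For
$u=X'$ the vector $u'$ is a non-zero multiple of the vacuum. We scale $X$
and $X'$ so that it is the vacuum. They will not be affected by later
rescalings of the $\phi_m$.

\subsection{Correlators}
The facts in this subsection can be found in \cite{TUY} and
\cite[Chapters 9, 10, 17]{FB} for the currents, and in \cite{AU1} for the
fermions.

Let $y_1,\dots,y_l\in C$ be distinct points, $l\ge1$, with local
coordinates and labels $\lambda_\alpha$. A \emph{conformal block} is a
functional $\Psi$ on $\bigotimes H_{\lambda_\alpha}$ which is invariant
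under the meromorphic $\mathfrak{sl}_2$-valued functions with poles at
the $y_\alpha$. It vanishes unless the total $h_0$-weight is zero. The
analogous functionals on $F^{\otimes l}$ form a line. A generator
vanishes unless the total fermion number is $g-1$, and it is non-zero on
$\bigotimes|s_\alpha\ra$ if $\mathcal O(\sum s_\alpha y_\alpha)$ has no
cohomology. Neither space changes if one adds a point with label $0$ and
inserts the vacuum there. We normalize the fermionic generator so that
its value on $b(x_1)\cdots b(x_g)c(y)$ is $\det(2\pi\ii\,\omega_i(x_{i'}))$.

The product of the two functionals gives \emph{correlators}
$$\la u\ra=\la u_1(y_1)\cdots u_l(y_l)\ra_\Psi,\qquad
u_\alpha\in M_{\lambda_\alpha},$$
in which any number of further vectors of $M_0$ may be inserted. They are
graded symmetric and vanish unless the total charge is $2g-2$. If
$v\in M_0$ is primary of weight $d$, then $\la v(x)u\ra$ is a meromorphic
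$d$-differential in $x$, with poles only at the $y_\alpha$. For any
$v\in M_0$, the Laurent expansion at $y_\alpha$ is obtained by replacing
$u_\alpha$ with $v(z)u_\alpha$.

Let $x$ be a further point, with a coordinate $z$ centered at $x$. The
\emph{Schiffer variation} $\delta_x$ is the derivative at $\epsilon=0$ of
the deformation in which a small disk about $x$ is replaced by a disk
with coordinate $z-\epsilon/z$. The other points and their coordinates
are unchanged. The $\delta_x$ span the tangent space to the moduli space.
A cotangent vector is a quadratic differential with at most simple poles
at the marked points. It pairs with $\delta_x$ to give its value at $x$,
and with the motion of a marked point to give its residue there. Poles of
higher order pair with changes of the local coordinates.

A family of conformal blocks over Teichm\"uller space, with tangent
vectors at the marked points, is \emph{parallel} if
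\begin{equation}\label{parallel}
\delta_x\la u\ra=\la T(x)u\ra-\frac{1-6/r}{12}\,S(x)\la u\ra .
\end{equation}
The normalized fermionic functional satisfies its own part of this
equation, with central charge $-2$; this amounts to Rauch's formula
$\delta_x\omega_i(y)=\omega_i(x)B(x,y)$. So \eqref{parallel} is a
condition on $\Psi$ alone. It defines the connection of Tsuchiya, Ueno
and Yamada, which is flat for this choice of the projective connection
$S$.

\subsection{Sewing and unitarity}\label{subsec:sewing}
Let $\ti C$ be a pointed curve with two further points $y',y''$ and
coordinates $z',z''$ at these points. Assume that $\ti C$ is either
connected of genus $g-1$, or has two components $C'\ni y'$ and
$C''\ni y''$ whose genera satisfy $g'+g''=g$. Let $C_q$ be obtained by
the identification $z'z''=q$. We give $C_q$ the homology basis of
$\ti C$. In the connected case we add a small positive circle $\fa_g$
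about $y'$, and a cycle $\fb_g$ which runs in $\ti C$ from $y''$ to $y'$.
On a disconnected curve all objects are defined as products.

\begin{theorem}[\cite{TUY,AU1,AU2,AU3}]\label{sewing}
The spaces of parallel blocks carry positive definite Hermitian products
with the following properties.
\begin{enumerate}
\item[(a)] Diffeomorphisms of labeled surfaces which respect the homology
bases act isometrically. If the homology basis is changed, multiplication
by a suitable holomorphic function is an isometry from the old space to
the new one.
\item[(b)] A parallel block on $\ti C$, with label $\lambda$ at both $y'$
and $y''$, determines a parallel block on $C_q$. For insertions $u$
outside the neck,
\begin{equation}\label{sew}
\la u\ra_{C_q}=(\pm1+O(q))\sum_w\big\la u\ (q^{L_0}w)(y')\
w^\vee(y'')\big\ra_{\ti C}.
\end{equation}
The series converges for small $q$, and the factor in front is
holomorphic and independent of $u$. Here $w$ and $w^\vee$ run over dual
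homogeneous bases of $M_\lambda$, for a fixed pairing which is symmetric
up to sign. The pairing preserves $L_0$-weights, matches charge $m$ with
charge $m^*$, and has $|s\ra^\vee=\pm|{-1-s}\ra$.
\item[(c)] The space of parallel blocks on $C_q$ is the orthogonal sum,
over $\lambda$, of the images of these maps. Each of the maps multiplies
norms by a positive constant that depends only on $\lambda$.
\end{enumerate}
\end{theorem}

Sewing is due to \cite{TUY} for the currents and is treated in
\cite{AU1} for the fermions. The parallel blocks form a modular functor
\cite{AU2}. By \cite{AU3} it is isomorphic to the Reshetikhin--Turaev
modular functor, which is unitary \cite{Tu,We}. This isomorphism supplies
the Hermitian products.

\section{The formula for Witten's class}\label{sec:formula}

\subsection{Statement of the formula}
Let $n\ge1$ and $2g-2+n>0$. Let $m_i=a_i+rs_i$ be regular integers with
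$m_1+\dots+m_n=2g-2$. For given $a$, such integers exist exactly if
$D\in\Z$, and then $D=g-1-\sum s_i\ge0$. Label the marked point $z_i$ by
the module containing $\phi_{m_i}$. For a parallel block $\Psi$ and
$\nu\in(\Z/2r)^g$, define a holomorphic $D$-form on Teichm\"uller space
by
\begin{equation}\label{Omega}
\Omega_{\Psi,\nu}(\delta_{x_1},\dots,\delta_{x_D})=
\big\la\sG(x_1)\cdots\sG(x_D)\,\phi_{m_1}(z_1)\cdots\phi_{m_n}(z_n)
\big\ra_{\Psi,\nu}.
\end{equation}
The subscript $\nu$ denotes a Fourier coefficient of the correlator. It
is defined in Subsections \ref{subsec:fourier} and \ref{subsec:norm}.
Letting $\Psi$ run over an orthonormal basis, put
$$\W_{g,n}(m)=\ii^{D^2}\sum_\Psi\ \sum_{\nu\in(\Z/2r)^g}
\Omega_{\Psi,\nu}\wedge\overline{\Omega_{\Psi,\nu}} .$$

\begin{theorem}[Loop group formula]\label{main}
Let $r\ge3$. The form $\W_{g,n}(m)$ descends to $\M_{g,n}$, and is a
closed tame sum of squares on $\Mb_{g,n}$. One can scale the vectors
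$\phi_m$ and choose constants $\gamma,\beta>0$, depending only on $r$, so
that for all $g,n,m$
$$W_{g,n}(a_1,\dots,a_n)=2^{-g}\,\gamma^{1-g}\,\beta^D\,
\big[\W_{g,n}(m_1,\dots,m_n)\big].$$
The classes $W_{g,0}$ are also represented by sums of squares.
\end{theorem}

The scalings and constants are fixed by the three- and four-point
functions in genus zero. The proof is given in Section \ref{sec:proof}.

\begin{corollary}\label{positive}
Let $W\in H^{2D}(\Mb_{g,n})$ be a Witten class, or a product of Witten
classes for possibly different values of $r$.
\begin{enumerate}
\item[(a)] For every subvariety $Y\subset\Mb_{g,n}$ and every monomial
$P$ in the $\psi$, $\kappa$ and $\lambda$ classes, $\int_YW\cdot P\ge0$.
In particular $W$ is nef.
\item[(b)] Let $f:Y\to\Mb_{g,n}$ be a morphism from a smooth projective
variety of dimension at least $D$, with an ample class $H$. If
$\int_Yf^*W\cdot H^{\dim Y-D}=0$, then $f^*W=0$ in cohomology.
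\end{enumerate}
\end{corollary}

\begin{proof}
Part (b) is immediate from Lemma \ref{squares}. For (a), recall that the
$\psi$ classes and the Hodge bundle are nef. Each $\kappa_i$ is the
push-forward of a power of $\psi_{n+1}$ from the universal curve. By
Mumford's relation the $\lambda_i$ agree with the Segre classes of the
Hodge bundle, so they are push-forwards of powers of the nef class
$\mathcal O(1)$ on its projectivization. Apply Lemma \ref{squares} to
smooth generically finite covers of the components of the corresponding
fiber product over $Y$.
\end{proof}

\begin{remark}
Theorem \ref{main} concerns Witten's class on $\Mb_{g,n}$. We make no
claim about the finer virtual class on the space of $r$-spin curves, of
which it is a push-forward.
\end{remark}

\subsection{Finite Fourier transform}\label{subsec:fourier}
Along $\fa_i$ the prime form $E(y,y')$ changes at most by a sign. Along
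$\fb_i$ it is multiplied by
$\pm\exp(-\pi\ii\tau_{ii}-2\pi\ii\int_{y'}^y\omega_i)$. Choose
$K\in\C^g$ and a nowhere vanishing holomorphic $g$-differential $\sigma$
on the universal cover of $C$, invariant along the $\fa_i$, with
multiplier
$$\exp2\pi\ii\big((g-1)\tau_{ii}+(2g-2)A_i(y)+K_i\big)$$
along $\fb_i$. For example, a meromorphic $1$-form $\eta$ with divisor
$\sum d_ww$ gives
\begin{equation}\label{sigma}
\sigma=\eta\prod_wE(\cdot,w)^{-d_w},\qquad K=-\sum_wd_wA(w).
\end{equation}
We let $\sigma$ depend holomorphically on $C$. For points $y_\alpha$ with
integer charges $m_\alpha$ of sum $2g-2$, and for $\mu\in\Z^g$, put
$U=\sum m_\alpha A(y_\alpha)+K$ and
\begin{align*}
P&=Z^{1/r}\prod_{\alpha<\alpha'}E(y_\alpha,y_{\alpha'})^{m_\alpha
m_{\alpha'}/2r}\prod_\alpha\sigma(y_\alpha)^{m_\alpha/2r},\\
\Theta^\mu&=P\,\exp\Big(\frac{\pi\ii}{2r}\,\mu\cdot\tau\mu
+\frac{\pi\ii}{r}\,\mu\cdot U\Big),\\
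\Theta_\nu&=\sum_{\mu\equiv\nu\bmod2r}\Theta^\mu=P\,\theta_\nu(U).
\end{align*}
Here $Z$ is a nowhere vanishing holomorphic function of $C$, to be fixed
below. These expressions have weight $\Delta_{m_\alpha}$ in $y_\alpha$,
and points of charge zero do not enter. The $\theta_\nu$ are the standard
basis of the theta functions of order $2r$ in the variable $U/2r$.

By a \emph{pair} we mean an insertion $X(p)X'(p')$. It contributes the
charges $2r$ at $p$ and $-2r$ at $p'$.

\begin{proposition}\label{fourier}
Let $u$ be a collection of $j$-primary insertions of total charge $2g-2$.
There are unique numbers $\la u\ra_\nu$ such that, for any number of
pairs in any position,
\begin{equation}\label{expansion}
\Big\la\prod_iX(p_i)X'(p_i')\ u\Big\ra=\sum_\nu\la u\ra_\nu\,\Theta_\nu .
\end{equation}
Here $\Theta_\nu$ is formed with the points of $u$ and those of the
pairs.
\end{proposition}

\begin{proof}
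Take $l\ge g$ pairs, and let $R$ be the left side divided by $P$. The
weights in $p_i,p_i'$ cancel, and $P$ involves these points with integer
exponents. By \eqref{vertex}, $R$ is holomorphic in all $p_i,p_i'$ on the
universal cover. It is symmetric in the $p_i$. When one of them moves
along $\fa_{i'}$, the function $R$ is unchanged. When it moves along
$\fb_{i'}$, the function is multiplied by
$\exp(-2\pi\ii(r\tau_{i'i'}+U_{i'}))$. The signs of the prime forms
cancel, since their total exponent is even. These are the multipliers of
$\theta_\nu(U)$, and the same holds for the $p_i'$.

Thus $R$, as a function of $p_1,\dots,p_g$, is a section of the pull-back
of a line bundle under the Abel map $S^gC\to\operatorname{Jac}(C)$. This
map is birational, so $R=\sum c_\nu\theta_\nu(U)$ with unique
coefficients $c_\nu$. They are holomorphic and single-valued in the
remaining points $p_i,p'_i$, hence constant. Letting $p_l\to p_l'$
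removes one pair from $R$, by the normalization of $X$ and $X'$. So the
$c_\nu$ do not depend on $l$, and \eqref{expansion} also holds for $l<g$.
\end{proof}

Each $\la u\ra_\nu$ is a linear combination of finitely many correlators
with pairs. The coefficients of this combination do not depend on the
insertions of charge zero, and the pairs may be placed away from any
given point. Therefore $\sQ,\sG,\sT$ have the same analytic properties
and Laurent expansions inside $\la\ \ra_\nu$ as inside $\la\ \ra$. Using
Lemma \ref{chiral}, we see that the right side of \eqref{Omega} is
antisymmetric in the $x_i$, regular on the diagonals, and a quadratic
differential in each $x_i$ with at most simple poles at the marked
points. Hence it does define a $D$-form.

We will also need insertions of $j$. Put
$$\Lambda_\mu(x)=\p_x\log\Big(\sigma(x)\prod_\alpha
E(x,y_\alpha)^{m_\alpha}\Big)+2\pi\ii\,\mu\cdot\omega(x).$$
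An additional pair at $(p,x)$ multiplies $\Theta^\mu$ by
$E(p,x)^{-2r}\exp\int_x^p\Lambda_\mu$. Expand in $p-x$ and compare with
\eqref{vertex}. It follows that insertions on the left side of
\eqref{expansion} multiply each term $\Theta^\mu$ on the right, according
to the rules
\begin{equation}\label{rules}
j(x)\mapsto\Lambda_\mu,\qquad
\no{jj}(x)\mapsto\Lambda_\mu^2+\frac{rS}3,\qquad
T^{ab}(x)\mapsto\frac{\Lambda_\mu^2}{4r}-\frac{\Lambda_\mu'}{2r}
+\frac S{12}.
\end{equation}
In the same way, $j(x_1)\cdots j(x_l)$ gives $\prod\Lambda_\mu(x_i)$ plus
terms in which some of the products $\Lambda_\mu(x_i)\Lambda_\mu(x_{i'})$
are replaced by $2rB(x_i,x_{i'})$.

\subsection{The normalization}\label{subsec:norm}

\begin{proposition}\label{ode}
The function $Z$ can be chosen, independently of $r$, in such a way that
\begin{equation}\label{coset}
\delta_x\la u\ra_\nu=\la\sT(x)\,u\ra_\nu
\end{equation}
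for all parallel blocks, and such that for $r=2$ every collection $u$ of
vectors $|s_\alpha\ra$ with $\sum s_\alpha=g-1$ satisfies
\begin{equation}\label{two}
\sum_\nu|\la u\ra_\nu|^2=2^g .
\end{equation}
These conditions determine $Z$ up to a constant of modulus one.
\end{proposition}

\begin{proof}
Start with $Z=1$ and apply $\delta_x$ to \eqref{expansion}. On the left
use \eqref{parallel}, the decomposition $T=\sT+T^{ab}$ and \eqref{rules}.
On the right use Lemma \ref{variation}(b). The terms containing
$\Lambda_\mu$ cancel, and we obtain
\begin{equation}\label{defect}
\delta_x\la u\ra_\nu=\la\sT(x)u\ra_\nu+\frac{\xi(x)}{r}\la u\ra_\nu,
\qquad \xi=\frac S2-\vartheta .
\end{equation}
Here $\xi$ depends neither on $r$ nor on the insertions.

Now let $r=2$. Then $e=f=0$, so $\sT=0$ by \eqref{susy}. Take for $u$ the
vector $|g-1\ra$ at a single point $y$. With $g$ generic pairs, the line
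bundle $\mathcal O((g-1)y+2\sum(p_i-p_i'))$ has no cohomology. Hence the
vector $(\la u\ra_\nu)_\nu$ is nowhere zero. By \eqref{defect} it is a
constant vector times $Z^{1/2}$, where $Z$ is a holomorphic function with
$\delta_x\log Z=\xi(x)$. Since $\xi$ does not depend on $y$, it has no
pole there, and $Z$ is a function of $C$ alone. Using this $Z$ in the
definition of $P$ removes the last term of \eqref{defect} for every $r$.

For $r=2$ all coefficients $\la u\ra_\nu$ are now constant. The field of
$|s\ra$ takes $|s'\ra$ to $\pm z^{ss'}(|s+s'\ra+O(z))$, and $P$ contains
the matching factor $E^{ss'}$. Letting points collide, we see that the
left side of \eqref{two} does not depend on $u$. A constant rescaling of
$Z$ makes it $2^g$. Uniqueness is clear from the case $r=2$.
\end{proof}

From now on $Z$ is chosen in this way. Since $\sL_n\phi_m=0$ for
$n\ge0$, Equation \eqref{coset} shows that \eqref{Omega} does not depend
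on the coordinates at the $z_i$.

\subsection{The holomorphic forms}

\begin{proposition}\label{closed}
The forms $\Omega_{\Psi,\nu}$ are closed. A change of the homology basis,
or of the other choices in the definition of $\Theta_\nu$, transforms the
vector $(\Omega_{\Psi,\nu})$ by a constant unitary matrix. Hence
$\W_{g,n}(m)$ descends to a closed form on $\M_{g,n}$, which is
equivariant under permutations of the marked points.
\end{proposition}

\begin{proof}
Write $\phi$ for the insertions at the marked points. Perform Schiffer
variations in disjoint disks about $x_0,\dots,x_D$. Along each coordinate
axis of this family, the remaining coordinate vector fields are again
Schiffer variations. By \eqref{coset},
$$d\Omega_{\Psi,\nu}(\delta_{x_0},\dots,\delta_{x_D})=
\sum_{i=0}^D(-1)^i\la\sG(x_0)\cdots\sT(x_i)\cdots\sG(x_D)\,\phi\ra_\nu .$$
By \eqref{susy} and $\sQ_0\phi_m=0$, this is the sum of the residues of
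the meromorphic $1$-form $\la\sQ(x)\sG(x_0)\cdots\sG(x_D)\phi\ra_\nu$.
It therefore vanishes.

For a fixed homology basis, Lemma \ref{variation}(a) and the uniqueness
of $|Z|$ show that the other choices only permute the $\Theta_\nu$ and
multiply them by constants of modulus one.

Now change the homology basis. The line bundle on the Jacobian in the
proof of Proposition \ref{fourier} stays the same, because its pull-back
to $S^gC$ is the bundle of symmetric $(r+1)$-differentials with
prescribed zeros and poles. Haar measure and a metric with translation
invariant curvature define an inner product on its sections, canonical up
to scale. For either basis, the $\theta_\nu$ are orthogonal and of equal
length. So the transition matrix $R$ is holomorphic in the moduli, and
$R^\dagger R$ is scalar. Differentiating shows that $R^{-1}dR$ is scalar.
Thus $R$ is a holomorphic function times a constant unitary matrix. By
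Theorem \ref{sewing}(a) the same is true for orthonormal bases of
parallel blocks, and the fermionic functional changes by a holomorphic
function.

The new Fourier coefficients therefore arise from the old ones by a
constant unitary matrix and a function $\chi$. Neither is affected by
insertions of charge zero. We may assume that the forms are not all zero.
Both sets of coefficients satisfy \eqref{coset}, so $\delta_x\chi=0$ and
$\chi$ is constant. Since the construction is natural under
diffeomorphisms, $|\chi|$ defines a homomorphism from
$\operatorname{Sp}(2g,\Z)$ to the positive reals. That group has finite
abelianization, so $|\chi|=1$.
\end{proof}

\section{Proof of the formula}\label{sec:proof}

The proof has three parts. We first determine the behavior of the forms
at a node. We then check that two of them are non-zero in genus zero.
Finally we verify the conditions of Theorem \ref{ppz}.

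\subsection{Factorization at a node}

\begin{proposition}\label{factor}
The form $\W_{g,n}(m)$ is a tame sum of squares. There are constants
$\gamma_\ell=\gamma_{\ell^*}>0$, one for each regular integer $\ell$,
with the following properties.
\begin{enumerate}
\item[(a)] The pull-back of $\W_{g,n}(m)$ to $\Mb_{g-1,n+2}$ is
$$\sum_\ell\gamma_\ell\,\W_{g-1,n+2}(m,\ell,\ell^*),$$
where $\ell$ runs over any set of representatives of the regular integers
modulo $2r$.
\item[(b)] For a separating node, let $m',m''$ be the charges on the two
sides and put $\ell=2g'-2-\sum m_i'$. If $\ell$ is regular, the pull-back
is
$$\gamma_\ell\,\W_{g',n'+1}(m',\ell)\wedge\W_{g'',n''+1}(m'',\ell^*).$$
Otherwise it is zero.
\end{enumerate}
\end{proposition}

\begin{proof}
The moduli of $\ti C$ and the parameter $q$ form a chart near a curve
with one node. Put $q=t^N$, with $N$ sufficiently divisible. Let $\Psi$
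be sewn from a parallel block on $\ti C$ with label $\lambda$ at
$y',y''$. If $\ell$ is regular and $\phi_\ell\in M_\lambda$, then by
Lemma \ref{chiral} we have $\phi_\ell^\vee=\epsilon_\ell\phi_{\ell^*}$
with $\epsilon_\ell\ne0$. Otherwise put $\epsilon_\ell=0$, and read any
term containing this factor as zero.

\smallskip
\emph{Step 1.} Let $u$ be a collection of $j$-primary insertions outside
the neck, of total charge $2g-2$. For the moment, use the provisional
normalization of Lemma \ref{degeneration}. We claim that $\la u\ra_\nu$
is holomorphic at $t=0$, and that
\begin{equation}\label{limit}
\la u\ra_\nu\big|_{t=0}=\zeta\,\epsilon_\ell\,
\big\la u\ \phi_\ell(y')\,\phi_{\ell^*}(y'')\big\ra_{\ti\nu},
\qquad|\zeta|=1 .
\end{equation}
In the separating case $\ti\nu=\nu$, and $\ell$ is determined by the
total charge on $C'$. In the non-separating case $\ell$ is any integer
with $\nu=(\ti\nu,\ell+1)$. The phase $\zeta$ does not depend on the
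insertions of charge zero.

Add pairs outside the neck, with both points of a pair on the same
component of $\ti C$, and compare \eqref{expansion} with \eqref{sew}. Let
$I_\ell$ be the part of the right side of \eqref{sew} in which $w$ has
charge $\ell$. By Lemma \ref{chiral},
\begin{equation}\label{leading}
I_\ell=\pm q^{\Delta_\ell}\Big(\epsilon_\ell\Big\la\prod XX'\ u\
\phi_\ell(y')\phi_{\ell^*}(y'')\Big\ra_{\ti C}+O(t)\Big).
\end{equation}
In the separating case only one value of $\ell$ contributes, and
$I_\ell=\sum_\nu\la u\ra_\nu\Theta_\nu$.

In the non-separating case we assert that
\begin{equation}\label{separate}
I_\ell=\sum_{\mu_g=\ell+1}\la u\ra_\mu\,\Theta^\mu
\end{equation}
as Laurent series in $t$, where the subscript $\mu$ is read modulo $2r$.
By Cramer's rule the $\la u\ra_\nu$ have at most poles at $t=0$. Since
$\Delta_\ell\to\infty$ as $|\ell|\to\infty$, Equation \eqref{leading} and
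Lemma \ref{degeneration} show that on each side only finitely many $\ell$
contribute to a given power of $t$. Insert $d$ copies of
$\frac1{2\pi\ii}\oint j(z')\,dz'$, over disjoint small circles about
$y'$. This multiplies $I_\ell$ by $\ell^d$. By \eqref{rules} and the
remark following it, it multiplies $\Theta^\mu$ by $(\mu_g-1)^d$. Indeed,
the $\fa_g$-period of $B$ is zero, and the limit of $\sigma$ has a simple
pole at $y'$. Thus the two sides of \eqref{separate} agree after
multiplication by $\ell^d$ and summation over $\ell$, for every $d\ge0$.
The Vandermonde determinant now gives \eqref{separate}.

In both cases, divide by $q^{\Delta_\ell}$ and apply Lemma
\ref{degeneration}. We obtain
$$\sum_{\ti\nu}\la u\ra_\nu\big(\zeta_\nu\ti\Theta_{\ti\nu}+O(t)\big)=
\pm\epsilon_\ell\sum_{\ti\nu}\la u\,\phi_\ell\,\phi_{\ell^*}\ra_{\ti\nu}
\,\ti\Theta_{\ti\nu}+O(t),$$
with roots of unity $\zeta_\nu$. With enough pairs, the
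$\ti\Theta_{\ti\nu}$ are linearly independent functions of their
positions. Evaluating at suitable positions gives a linear system for the
$\la u\ra_\nu$ which is invertible at $t=0$. This proves the claim.

\smallskip
\emph{Step 2.} The $\Theta_\nu$ of Proposition \ref{ode} are
$Z_1^{1/r}$ times the provisional ones, where the function $Z_1$ does not
depend on $r$. Take $r=2$ and $u$ as in \eqref{two}. The provisional
coefficients are then $Z_1^{1/2}$ times constants, whose squared moduli
have sum $2^g$. By Step 1, $Z_1^{1/2}$ is holomorphic at $t=0$. For $r=2$
we have $\epsilon_\ell=\pm1$ for even $\ell$, and $\epsilon_\ell=0$ for
odd $\ell$. So \eqref{limit} and \eqref{two} give, at $t=0$,
$$2^g|Z_1|=2\cdot2^{g-1}\qquad\mbox{or}\qquad2^g|Z_1|=2^{g'}2^{g''}$$
in the two cases. Hence $|Z_1|=1$ at $t=0$. It follows that for every
$r$, the claim of Step 1 also holds with the normalization of Proposition
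\ref{ode}.

\smallskip
\emph{Step 3.} The logarithmic cotangent space of $\Mb_{g,n}$ consists of
the sections of the square of the dualizing sheaf with at most simple
poles at the marked points. Such a section is determined by its values at
finitely many points outside the neck, also for $q=0$. At $q=0$ the
coefficient of $dq/q$ is given by the double pole at $y'$. The sections
without double pole form the cotangent space of the boundary divisor.

Apply \eqref{limit} to the insertions in \eqref{Omega}. It shows that
$\Omega_{\Psi,\nu}$ is a logarithmic form on the cover $q=t^N$. Its value
at $t=0$ has only simple poles at $y',y''$, because $\sG_n$ kills
$\phi_\ell$ and $\phi_{\ell^*}$ for $n\ge0$. So the residue along $t=0$
vanishes, and $\Omega_{\Psi,\nu}$ is holomorphic. Its restriction to
$t=0$ is $\zeta\epsilon_\ell$ times the form \eqref{Omega} for $\ti C$.
In the separating case, the fermion number fixes how many of the $\sG$'s
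lie on each component, so the latter form is the wedge product of the
forms for $C'$ and $C''$.

Choose the orthonormal basis according to Theorem \ref{sewing}(c), and
sum over $\Psi$ and $\nu$. For each regular $\ell$ exactly one $\lambda$
contributes. This gives (a) and (b) on the open part of the boundary. The
constant $\gamma_\ell$ is $|\epsilon_\ell|^2$ divided by the square of
the constant in Theorem \ref{sewing}(c).

Finally, consider a curve with several nodes, and the cover $q_i=t_i^N$
of a neighborhood. By Proposition \ref{closed} and what we have just
shown, the forms $\Omega_{\Psi,\nu}$ have trivial monodromy about each
divisor $t_i=0$, and are holomorphic outside codimension two. They extend
by Hartogs' theorem.
\end{proof}

\subsection{Two computations in genus zero}
From now on $r\ge3$. In genus zero there is only one Fourier coefficient,
namely the correlator divided by $P$.

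\begin{lemma}\label{genuszero}
\begin{enumerate}
\item[(a)] If $a_1+a_2+a_3=k$, then $\W_{0,3}(m_1,m_2,m_3)>0$.
\item[(b)] The integral of $\W_{0,4}(1,1,-2,-2)$ is positive.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Here $\sum s_i=-1$. The fermionic correlator is non-zero, since
$\mathcal O(-1)$ has no cohomology. An odd number of the $s_i$ are odd.
Up to order, the labels are therefore $(a_1,a_2,a_1+a_2)$ or
$(k-a_1,k-a_2,k-a_3)$. Both triples satisfy the level $k$ fusion rules,
so there is a block $\Psi\ne0$. We must show that $\Psi(v)\neq0$ for
$v=v_{m_1}\otimes v_{m_2}\otimes v_{m_3}$.

Since $H^1(\mathcal O(\sum s_iz_i))=H^1(\mathcal O)=0$, the direct sum of
the three loop algebras is spanned by three subalgebras. These are the
algebra $\mathfrak o$ of global meromorphic functions, the span
$\mathfrak f$ of all modes of $f$, and the stabilizer of the line $\C v$,
which is given by \eqref{extremal}. By the Poincar\'e--Birkhoff--Witt
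theorem, the tensor product of the three modules is
$U(\mathfrak o)U(\mathfrak f)v$. The vector $v$ has $h_0$-weight
$\sum(a_i+ks_i)=0$, and $\mathfrak f$ lowers this weight. Hence $\Psi$ is
determined by $\Psi(v)$.

(b) Up to scalars $\phi_{-2}=c$, and $\sG_{-1}c=f/r$. Let $\Psi$ be the
non-zero block with labels $(1,1,0,0)$. The value of $\Omega_\Psi$ on
$\p/\p z_4$ is a non-zero multiple of
$$\la\phi_1(z_1)\phi_1(z_2)\,c(z_3)f(z_4)\ra=
\pm\Big(\frac1{z_4-z_1}-\frac1{z_4-z_2}\Big)\Psi(f_0v_1\otimes v_1)\ne0.$$
So $\W_{0,4}(1,1,-2,-2)$ is a non-negative $2$-form which is not zero.
\end{proof}

\subsection{Conclusion of the proof}
We first scale the $\phi_m$. Consider the commutative algebra with a
basis $\varepsilon_m$ indexed by the regular integers, and with product
$$\varepsilon_m\varepsilon_{m'}=\gamma_{m+m'}\,
\W_{0,3}\big(m,m',(m+m')^*\big)\,\varepsilon_{m+m'}
\qquad\mbox{if }a+a'\le k,$$
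and $\varepsilon_m\varepsilon_{m'}=0$ otherwise. By Lemma
\ref{genuszero}(a) the displayed structure constants are positive. The
algebra is associative. Indeed, if $a+a'+a''>k$, both triple products are
zero. If $a+a'+a''\le k$, then $\W_{0,4}(m,m',m'',(m+m'+m'')^*)$ is a
closed $0$-form, hence constant, and Proposition \ref{factor}(b) at two
boundary points gives the required identity.

Multiplying $\phi_m$ by a positive number has the effect of multiplying
$\varepsilon_m$ by its square. We can thus make $\varepsilon_0$
idempotent. It is then the unit, and $\varepsilon_r$ is invertible. Scale
the remaining vectors so that
$\varepsilon_{a+rs}=\varepsilon_1^a\varepsilon_r^s$. All non-zero
structure constants are now $1$. In other words
$$\gamma_{m_3}\W_{0,3}(m_1,m_2,m_3)=1\qquad\mbox{if }a_1+a_2+a_3=k.$$
Using the triple $(m,m^*,0)$ in two orders, we find that all $\gamma_m$
have a common value $\gamma$.

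Next consider $\W_{g,n+1}(m_1,\dots,m_n,rs)$, where $2g-2+n>0$. Since
$\sG_{-1}\phi_{rs}=0$, the forms $\Omega_{\Psi,\nu}$ have zero
contraction with $\p/\p z_{n+1}$. So our closed form is basic for the
forgetful map $\pi:\M_{g,n+1}\to\M_{g,n}$, whose fibers are connected.
The form of which it is the pull-back is found by restricting to the
boundary divisor where $z_{n+1}$ meets $z_i$. By Proposition
\ref{factor}(b),
\begin{equation}\label{unit}
\W_{g,n+1}(m_1,\dots,m_n,rs)=\pi^*\W_{g,n}(m_1,\dots,m_i+rs,\dots,m_n)
\end{equation}
for each $i$. Comparing two values of $i$ shows that $\W_{g,n}(m)$
depends only on the residues $a_i$. For $n=0$ and $r\mid2g-2$, define
$\W_{g,0}$ by $\pi^*\W_{g,0}=\W_{g,1}(2g-2)$. This is a tame sum of
squares, since $\Mb_{g,1}\to\Mb_g$ has local sections avoiding the nodes.

By Lemma \ref{genuszero}(b) there is a number $\beta>0$ with
$$\gamma\beta\int\W_{0,4}(1,1,-2,-2)=\frac1r.$$
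Put
$$w_{g,n}(a)=2^{-g}\gamma^{1-g}\beta^D\,[\W_{g,n}(m)]
\in H^{2D}(\Mb_{g,n})$$
if $D\in\Z$, and $w_{g,n}(a)=0$ otherwise. Property (W1) holds by
Proposition \ref{closed}, and (W3) by \eqref{unit}. Property (W4) holds
by the choice of $\gamma$ and $\beta$.

It remains to check (W2). If $\ell$ has residue $b$, then $\ell^*$ has
residue $k-b$. The degree $D$ is additive under gluing. At a separating
node at most one term in (W2) is non-zero, and there is none if $\ell$ is
not regular. So the formula follows from Proposition \ref{factor}(b),
with the constant $\gamma$ absorbed by $\gamma^{1-g}$. At a
non-separating node each residue $b$ occurs twice in Proposition
\ref{factor}(a), and this factor is absorbed by $2^{-g}$. The case $n=0$
follows from the case $n=1$, because forgetful pull-backs are injective
in cohomology. By Theorem \ref{ppz}, $w_{g,n}=W_{g,n}$. This proves
Theorem \ref{main}. \qed

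\appendix
\section{Variation and degeneration of the abelian factors}

\subsection{Variation}

\begin{lemma}\label{variation}
\begin{enumerate}
\item[(a)] A change of $\sigma$, of $K$, of the lifts of the $y_\alpha$
or of the branches acts on the $\Theta^\mu$ by a composition of three
operations: a translation of $\mu$; multiplication by roots of unity
depending only on $\mu$ modulo $2r$; and multiplication of $Z$ by a
function of $C$ which is independent of $r$ and of the insertions.
\item[(b)] Let $Z=1$. For generic $x$ there is a coordinate at $x$ in
which
$$\delta_x\log\Theta^\mu=\frac{\Lambda_\mu^2}{4r}
-\frac{\Lambda_\mu'}{2r}+\frac{\vartheta(x)}r .$$
The coordinate and $\vartheta(x)$ are independent of $r$, of $\mu$, and
of the points $y_\alpha$ and their charges.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Moving $y_\alpha$ along $\fa_i$ multiplies $\Theta^\mu$ by
$e^{\pi\ii m_\alpha\mu_i/r}$, and moving it along $\fb_i$ replaces
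$\mu_i$ by $\mu_i+m_\alpha$. Both statements hold up to a root of unity
independent of $\mu$. Adding $v\in\Z^g$ to $K$ gives the factor
$e^{\pi\ii\mu\cdot v/r}$. The ratio of two choices of $\sigma$ has no
zeros and has constant multipliers, trivial along the $\fa_i$. It is
therefore $\varrho\,e^{2\pi\ii v\cdot A}$ with $\varrho\in\C^\times$ and
$v\in\Z^g$, and $K$ changes by $\tau v$. This replaces $\Theta^\mu$ by
$$\big(\varrho^{g-1}e^{-\pi\ii(v\cdot\tau v/2+v\cdot K)}\big)^{1/r}\,
\Theta^{\mu+v}.$$

(b) Put $u(y)=\p_x\log E(x,y)$, and let primes denote derivatives in $x$.
Rauch's formulas \cite{Fa2} read
\begin{gather*}
\delta_x\tau_{ii'}=2\pi\ii\,\omega_i(x)\omega_{i'}(x),\qquad
\delta_xA(y)=\omega(x)\big(u(y)-u(y_0)\big),\\
\delta_x\log E(y_1,y_2)=-\tfrac12\big(u(y_1)-u(y_2)\big)^2 .
\end{gather*}
The $1$-form $\eta_0=\sigma E(\cdot,y_0)^{2g-2}$ has divisor $(2g-2)y_0$,
and multipliers $1$ along $\fa_i$ and $e^{2\pi\ii K_i}$ along $\fb_i$.
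For $x\ne y_0$ choose the coordinate so that $\eta_0=dz$. Since
$d(z-\epsilon/z)=(1+\epsilon/z^2)\,dz$, the function $\delta_x\log\eta_0$
has principal part $z^{-2}$ at $x$. It has no other poles, no
$\fa$-periods, and $\fb$-periods $2\pi\ii\,\delta_xK$. Hence
$$\delta_x\log\eta_0(y)=-u'(y)+\mathrm{const},\qquad
\delta_xK=-\omega'(x).$$
Give $y_0$ the charge $m_0=2-2g$, so that the total charge is zero, and
put $\Lambda=\sum_{\alpha\ge0}m_\alpha u(y_\alpha)$. In our coordinate
$\Lambda_\mu=\Lambda+2\pi\ii\,\mu\cdot\omega$. Writing $\sigma$ in terms
of $\eta_0$, and using
$$\sum_{0\le\alpha<\alpha'}m_\alpha m_{\alpha'}
\big(u(y_\alpha)-u(y_{\alpha'})\big)^2=-\Lambda^2,$$
we obtain
$$\delta_x\log P=\frac{\Lambda^2}{4r}-\frac{\Lambda'}{2r}
+\frac{\vartheta}{r},\qquad\delta_xU=\Lambda\,\omega-\omega',$$
with $\vartheta$ as stated. Adding the variation of the exponential
factor in $\Theta^\mu$ completes the square.
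\end{proof}

\subsection{Degeneration}
We use the notation of Subsection \ref{subsec:sewing}. Let
$\ti\Theta^{\ti\mu}$ be formed on $\ti C$, with the given charges and the
additional charges $\ell$ at $y'$ and $\ell^*$ at $y''$. In the
non-separating case $\ell$ is arbitrary and $\mu=(\ti\mu,\ell+1)$. In the
separating case $\ell$ is determined by the total charge on $C'$, and
$\mu=\ti\mu$.

\begin{lemma}\label{degeneration}
One can choose $\sigma$ and a provisional function $Z$ on the sewing
chart, both independent of $r$, such that for points outside the neck
$$\Theta^\mu=q^{\Delta_\ell}\big(\zeta\,\ti\Theta^{\ti\mu}+O(q)\big).$$
The bracket is holomorphic at $q=0$. The factor $\zeta$ is a root of
unity, which depends on $\ti\mu$ only modulo $2r$ and is unaffected by
pairs lying on one component. The expansion may be summed over $\ti\mu$.
\end{lemma}

\begin{proof}
Take a meromorphic section $\eta$ of the relative dualizing sheaf which
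is invertible near the node, and define $\sigma,K$ by \eqref{sigma}. At
$q=0$ it gives a $1$-form $\ti\eta$ on $\ti C$, having simple poles with
opposite residues at $y',y''$. Use $\ti\eta$ to define $\ti\sigma,\ti K$.
We first compute with $Z=\ti Z=1$, using the standard degeneration
formulas for $\omega$, $\tau$ and $E$ \cite[Chapter III]{Fa1}, \cite{Ya}.
We write $\sim$ if the ratio of the two sides is holomorphic in $q$ and
is a root of unity at $q=0$.

In the non-separating case $E\sim\ti E$, the first $g-1$ differentials
converge to those of $\ti C$, and
$2\pi\ii\,\omega_g\to d\log(\ti E(\cdot,y')/\ti E(\cdot,y''))$. Thus
$\tau_{ig}\to\int_{y''}^{y'}\ti\omega_i$ for $i<g$, and
\begin{gather*}
e^{2\pi\ii\tau_{gg}}\sim\frac{q}{\ti E(y',y'')^2},\qquad
\sigma\sim\frac{\ti\sigma}{\ti E(\cdot,y')\ti E(\cdot,y'')},\\
e^{2\pi\ii U_g}\sim\frac{\ti\sigma(y')}{\ti\sigma(y'')}
\prod_\alpha\Big(\frac{\ti E(y_\alpha,y')}{\ti E(y_\alpha,y'')}
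\Big)^{m_\alpha}.
\end{gather*}
Moreover $U_i+(\ell+1)\tau_{ig}\to\ti U_i$ for $i<g$. Substituting, and
using $(\ell+1)^2=4r\Delta_\ell+1$, we get
$$\Theta^\mu\sim q^{\Delta_\ell}
\Big(\frac{q^{1/2}\,\ti\sigma(y')\ti\sigma(y'')}{\ti E(y',y'')}
\Big)^{1/2r}\ti\Theta^{\ti\mu}.$$

In the separating case $\tau\to\ti\tau$ and $U\to\ti U$. For two points
on the same component $E\sim\ti E$. For $x\in C'$ and $y\in C''$ one has
$E(x,y)\sim q^{-1/2}\ti E(x,y')\ti E(y'',y)$. It follows that on $C'$
$$\sigma\sim\varrho\,q^{g''}\,
\frac{\ti\sigma}{\ti\sigma(y')\,\ti E(\cdot,y')^{2g''}},\qquad
\varrho=\frac{\ti\sigma(y')\ti\sigma(y'')}{q^{1/2}\Res_{y'}\ti\eta},$$
and symmetrically on $C''$. The given charges have sum $2g'-2-\ell$ on
$C'$ and $2g''+\ell$ on $C''$. Substituting, we get
$$\Theta^\mu\sim q^{\Delta_\ell}\Big(\varrho^{g-1}q^{g'g''}\,
\ti\sigma(y')^{1-g'}\ti\sigma(y'')^{1-g''}\Big)^{1/r}\ti\Theta^{\ti\mu}.$$

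In both cases the extra factor is the $r$-th root of a function which is
independent of $r$, of $\mu$ and of the insertions. We choose $Z$ so that
it cancels this factor and supplies the normalization $\ti Z$ of
Proposition \ref{ode} on $\ti C$. The roots of unity come from signs,
from branches and from integer shifts of $U$, which gives the statement
about $\zeta$. Sums over $\ti\mu$ converge uniformly near $q=0$, because
$\operatorname{Im}\ti\tau$ is positive definite.
\end{proof}

\end{document}
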